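\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\proof}{{\par\noindent {\bf Proof}\space\space}}
\newcommand{\proofbox}{\begin{flushright}$\Box$\end{flushright}}
\newcommand{\cgnd}{{\cal G}_{n,d}}
\newcommand{\chnd}{{\cal H}_{n,d}}
\newcommand{\cind}{{\cal I}_{n,d}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cR}{{\cal R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bj}{{\bf j}}
\newcommand{\prob}[1]{{\rm Prob}\left\{ #1 \right\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
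\newcommand{\es}[1]{[\![\,#1\,]\!]}
\newcommand{\ord}{{\rm ord}}
\newcommand{\lird}{\lambda_{\rm Irred}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\Av}{{\rm Av}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\pa}{{\rm pa}}
\newcommand{\cyc}{{\rm cyc}}
\DeclareMathOperator*{\avg}{avg}

\title{A Tracy--Widom Type Tail Bound for Alon's Second Eigenvalue Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge4$ be even, and let $G$ be the $d$-regular graph built from $d/2$
independent random permutations of $n$ points. Friedman proved that, for fixed
$\epsilon>0$, some nontrivial eigenvalue of $G$ exceeds $2\sqrt{d-1}+\epsilon$
in absolute value with probability $O(n^{-\tau})$, where
$\tau=\lceil(\sqrt{d-1}+1)/2\rceil-1$. We show that for all $n$ and all
$\epsilon\ge0$ this probability is at most
$$
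C\exp(-cn\epsilon^{3/2})+Cn^{-\tau},
$$
with $c,C>0$ depending only on $d$. The first term has the form of the
Tracy--Widom tail, with no logarithmic or polynomial loss. The second cannot be
improved unless $d-1$ is a square. In particular, Friedman's theorem holds, with
its original probability, for $\epsilon=C(\log n/n)^{2/3}$. We obtain the last
statement in two further models of random graph.
\end{abstract}

\section{Introduction}

A $d$-regular graph, $G$, on $n$ vertices has real adjacency eigenvalues
$d=\lambda_1\ge\cdots\ge\lambda_n$, and its quality as an expander is governed by
$$
\lambda(G)=\max_{i>1}|\lambda_i|.
$$
Alon \cite{alon} conjectured that the second eigenvalue of a typical such graph
is at most $2\sqrt{d-1}+\epsilon$, for any fixed $\epsilon>0$. Our purpose is to
bound the probability of an excess of $\epsilon$ for all $\epsilon$ and $n$ at once.

Let $d\ge4$ be even, and let $\pi_1,\ldots,\pi_{d/2}$ be independent uniform
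permutations of $[n]=\{1,\ldots,n\}$. Joining $x$ to $\pi_i(x)$ for every $x$
and $i$ gives a random $d$-regular graph; this model is denoted $\cgnd$. Set
$$
\tau=\bigl\lceil(\sqrt{d-1}+1)/2\bigr\rceil-1,\qquad
\tau^*=\bigl\lfloor(\sqrt{d-1}+1)/2\bigr\rfloor .
$$
These are equal unless $d-1$ is a square, and then $\tau^*=\tau+1$. The main
theorem of Friedman \cite{friedman} says that for each fixed $\epsilon>0$ we have
$\lambda(G)\le2\sqrt{d-1}+\epsilon$ with probability $1-O(n^{-\tau})$, while
$\lambda_2>2\sqrt{d-1}$ with probability at least $cn^{-\tau^*}$. We prove the
following.

\begin{theorem}\label{th:main}
For each even $d\ge4$ there are constants $c,C>0$ such that for all $n\ge2$ and
all $\epsilon\ge0$, a random $G\in\cgnd$ satisfies
$$
\prob{\lambda(G)>2\sqrt{d-1}+\epsilon}\le C\exp(-cn\epsilon^{3/2})+Cn^{-\tau}.
$$
\end{theorem}

\begin{corollary}\label{cr:main}
There is a $C=C(d)$ such that with probability at least $1-Cn^{-\tau}$ we have
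$$
\lambda(G)\le2\sqrt{d-1}+C(\log n/n)^{2/3}.
$$
Also $\E\,(\lambda(G)-2\sqrt{d-1})_+\le Cn^{-2/3}$.
\end{corollary}

Friedman's theorem has previously been sharpened in two separate directions. The
first is to let $\epsilon$ tend to zero. Bordenave \cite{bordenave} gave a proof
with $\epsilon$ roughly an inverse power of $\log n$, and Huang and Yau \cite{hy}
reached a small negative power of $n$. For uniformly random simple regular graphs,
Huang, McKenzie and Yau \cite{hmy} allow $\epsilon=n^{-2/3+a}$, for any fixed
$a>0$, with failure probability $n^{-(1-a)\omega_d}$ for an integer
$\omega_d\ge1$. They also prove that the fluctuations of $\lambda_2$ on the scale
$n^{-2/3}$ follow the Tracy--Widom law.

The second direction is to pin down the probability. Chen, Garza-Vargas, Tropp
and van Handel \cite{cgtv}, using results of Puder \cite{puder}, show that in
$\cgnd$, for $0<\epsilon\le\epsilon_0(d)$,
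\begin{equation}\label{eq:cgtv}
\frac{1-o(1)}{n^{\tau^*}}\le\prob{\lambda(G)\ge2\sqrt{d-1}+\epsilon}
\le\frac{C\log(2e/\epsilon)}{n^{\tau^*}\,\epsilon^{4(\tau^*+1)}}.
\end{equation}
This is sharp for fixed $\epsilon$, but the upper bound is empty for
$\epsilon\le n^{-1/4}$. Results for fixed $\epsilon$ on covering graphs and on
polynomials in permutations are due to Friedman and Kohler \cite{fk} and to
Parraud \cite{parraud}.

Theorem~\ref{th:main} gives the right scale and the right probability together.
If $d-1$ is not a square, it and the lower bound in (\ref{eq:cgtv}) show that the
probability has exact order $n^{-\tau}$, uniformly for
$C(\log n/n)^{2/3}\le\epsilon\le\epsilon_0/2$. The first term is the bound known
for Gaussian matrices \cite{lr}; see \cite{fs} for Wigner matrices. Its scale
cannot be improved: by \cite{hmy} and the contiguity theorem of \cite{gjkw}, the
probability stays bounded away from zero when $\epsilon=O(n^{-2/3})$.

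We leave two things open. We do not prove a lower bound of the form
$\exp(-Cn\epsilon^{3/2})$ uniformly in $\epsilon$. And when $d-1$ is a square we
do not determine the transition from the exponent $\tau$ to the exponent
$\tau^*$. See Section~\ref{se:closing}.

The term $n^{-\tau}$ comes from Friedman's {\em supercritical tangles}, which are
subgraphs with too many non-backtracking walks (see Section~\ref{se:background}).
We deduce Theorem~\ref{th:main} from the following stronger statement, which says
that tangles of bounded size are the only source of polynomial terms.

\begin{theorem}\label{th:free}
For each even $d\ge4$ and each integer $K\ge1$ there are $R,c,C>0$ with the
following property. For all $n\ge2$ and $\epsilon\ge0$, the probability that
$G\in\cgnd$ has $\lambda(G)>2\sqrt{d-1}+\epsilon$, and yet contains no
supercritical tangle with at most $R$ edges, is at most
$$
C\exp(-cn\epsilon^{3/2})+Cn^{-K}.
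$$
\end{theorem}

Since $K$ is arbitrary, this survives conditioning on events of polynomially
small probability. Let $\chnd$ be the model in which each $\pi_i$ is a uniform
$n$-cycle, and let $\cind$ ($n$ even) be the union of $d$ independent uniform
perfect matchings. For even $d$ we can then improve Friedman's theorems on these
models as well.

\begin{theorem}\label{th:other}
Let $d\ge4$ be even and $\tau'=\lceil\sqrt{d-1}\,\rceil-1$. In $\chnd$ and in
$\cind$ we have $\lambda(G)\le2\sqrt{d-1}+C(\log n/n)^{2/3}$ with probability at
least $1-Cn^{-\tau'}$, where $C=C(d)$.
\end{theorem}

Our method is not a trace method. We regard the adjacency matrix as one
operator, $A$, acting on functions of the pair (graph, vertex). Such functions
are graded by their degree, or {\em level}, as polynomials in the edges, and $A$
changes the level by at most one. The heart of the proof is that on levels at
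most $j$, apart from the trivial eigenvalue and a term due to tangles, $A$ is
bounded by $2\sqrt{d-1}+O(j/n)$. So an eigenfunction with eigenvalue
$2\sqrt{d-1}+\epsilon$ must live on levels of order at least $\epsilon n$. Below
these levels it decays at a rate of order $\sqrt\epsilon$ per level. The product
of these two numbers is the exponent $n\epsilon^{3/2}$.

Several ingredients come from elsewhere. Tangles, their orders, and the idea of
discarding their long paths are from \cite{friedman}. Levels on the symmetric
group are as in \cite{efp}. Reading a low level function as a superposition of
``recorded'' partial permutations is suggested by the compressed oracles of
Zhandry \cite{zhandry} and Rosmanis \cite{rosmanis}. Letting a random matrix act
on polynomials of bounded degree in its entries is classical for Gaussian
matrices (Fock space), and is used for independent entries in \cite{twosided}.
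The decay estimate is Agmon's argument \cite{agmon}. Our proofs use none of the
eigenvalue bounds quoted above.

Section~\ref{se:background} fixes terminology and collects facts about the
symmetric group. Section~\ref{se:recorded} expresses $A$ in terms of recorded
graphs. Section~\ref{se:hardy} proves an inequality for a single graph, and
Section~\ref{se:main} uses it to bound $A$ on low levels.
Section~\ref{se:tangles} compares recorded tangles with actual ones.
Section~\ref{se:trial} constructs a trial function, whose only role is to remove a
polynomial factor from the final bound. Section~\ref{se:finish} proves
Theorems~\ref{th:free} and \ref{th:main}, and Section~\ref{se:other} proves
Theorem~\ref{th:other}.

Throughout we fix $d$ and $K$ and write
$$
r=d/2,\qquad q=d-1,\qquad u=q^{-1/2},\qquad \rho=2\sqrt q .
$$
The letters $c,C$ and the $O(\,\cdot\,)$ notation refer to constants depending
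only on $d$ and $K$. We may and do assume that $n$ is sufficiently large. The
letter $\sigma$ is a sign, $\pm1$, which lets us treat both ends of the spectrum
together.

\section{Background and Terminology}\label{se:background}

In this section we fix our language for graphs and recall what we need about
functions on the symmetric group.

\subsection{Graph Terminology}

Loops and multiple edges are allowed, and a loop adds $2$ to the degree of its
vertex and to the adjacency matrix. We write $|H|$ for the number of edges of $H$.
The {\em order}, $\ord(H)$, is the number of edges minus the number of vertices,
so that
\begin{equation}\label{eq:degrees}
\sum_v(\deg v-2)=2\,\ord(H).
\end{equation}
A {\em leaf} is a vertex of degree one, and $H$ is {\em pruned} if all its degrees
are at least two. A {\em beaded path} is a path whose interior vertices have
degree two; its two ends may coincide. A component that is a cycle counts as one
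maximal beaded path.

Let $\lird(H)$ be the spectral radius of the non-backtracking matrix of $H$. It
does not change when a leaf is deleted. We call $H$ {\em supercritical} if
$\lird(H)\ge\sqrt q$, and a {\em supercritical tangle} if it is also connected
and pruned.

Let $\Pi=\{\pi_1^{\pm1},\ldots,\pi_r^{\pm1}\}$. A {\em partial graph}, $\Gamma$,
is an $r$-tuple of partial injections of $[n]$, viewed as a $\Pi$-labelled graph
on $[n]$. Each of its edges gives two directed edges, $e=(x,s,y)$ and
$\bar e=(y,s^{-1},x)$, with $s\in\Pi$; we call $x$ the tail and $y$ the head of
$e$. The pair $(x,s)$ is {\em used} if $\Gamma$ has such an edge, and {\em free}
otherwise. Let $\bj(\Gamma)=(j_1,\ldots,j_r)$ count the edges of the $r$
injections. Let $1_\Gamma$ be the indicator of the event $\Gamma\subset G$, and
$p(\Gamma)$ its probability.

If $(x,s)$ is free and $s=\pi_i^{\pm1}$, then $e=(x,s,y)$ can be added to $\Gamma$
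for exactly $n-j_i$ values of $y$. We write $\avg_y$ for the average over these
values. Note that
\begin{equation}\label{eq:p}
p(\Gamma+e)=p(\Gamma)/(n-j_i).
\end{equation}

\subsection{Levels}

We use the branching rule, the hook formula, and Schur orthogonality; see
\cite{sagan}. Give $S_n$ the uniform probability measure, and write
$L^2(S_n)=\bigoplus_\nu\cL_\nu$ for the isotypic decomposition, $\nu$ being a
partition of $n$. The {\em level} of $\nu$, and of $\cL_\nu$, is $n-\nu_1$.

Let $(\cR_gf)(\pi)=f(\pi g)$. For $X\subset[n]$, let $Q_X$ be the average of
$\cR_g$ over $g\in\Sym([n]\setminus X)$; this is the conditional expectation
given $\pi|_X$. By the branching rule, $Q_X$ vanishes on a component of level $j$
exactly when $|X|<j$. Hence the functions of level at most $j$ are the span of the
$1_\Gamma$ with $|\Gamma|\le j$.

Under right translation by $\Stab(x)\cong S_{n-1}$, a function of level $j$ splits
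into parts of levels $j$ and $j-1$. Let $P_x$ be the projection onto the second
part. Define $P'_x$ in the same way using left translation.

\begin{lemma}\label{lm:rep}
Let $j\le n/4$, let $\nu=(n-j,\mu)$, and let $\nu^-=(n-j-1,\mu)$. On $\cL_\nu$ the
following hold.
\begin{enumerate}
\item $\sum_{|X|=j}Q_X$ is a scalar, equal to $1+O(j/n)$.
\item $\sum_{|X|=j,\,X\ni x}Q_X=\kappa_xP_x$, where $\kappa_x$ is self-adjoint,
commutes with $P_x$, and has $\|\kappa_x-1\|=O(j/n)$.
\item $\frac1n\sum_xP_x=1-\dim\nu^-/\dim\nu\le2j/n$.
\item If $f\in\cL_\nu$ and $P_xf=0$, and if $f'$ has level $j$ and $P'_yf'=0$, then
$$
\E\bigl[1_{\pi(x)=y}\,ff'\bigr]=\frac{\dim\nu}{n\dim\nu^-}\;\E[ff'] .
$$
\end{enumerate}
\end{lemma}
\proof The hook formula gives
$$
\dim\nu=\frac{\dim\mu}{j!}\prod_{i=1}^j(n-j+i-\mu_i).
$$
The sum in (1) is central. Each $Q_X$ has rank $\dim\mu$ on the irreducible
representation $\nu$, so the scalar is
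$$
\binom nj\frac{\dim\mu}{\dim\nu}=\prod_{i=1}^j\frac{n-j+i}{n-j+i-\mu_i}=1+O(j/n),
$$
because $\sum\mu_i=j$. Statement (2) is (1) for the group $\Stab(x)$ and the level
$j-1$. The sum in (3) is also central, and $1-P_x$ projects onto the constituent
$\nu^-$. Taking traces gives the equality, and the formula for $\dim\nu$ gives the
inequality.

For (4), suppose first that $f'\in\cL_\nu$. Let $\varrho$ be the orthogonal
irreducible representation $\nu$, and let $\Pi_x$ project onto its
$\Stab(x)$-constituent $\nu^-$. Write $f=\Tr(a\varrho(\cdot))$ and
$f'=\Tr(a'\varrho(\cdot))$. The hypotheses say that $a=\Pi_xa$ and $a'=a'\Pi_y$.
If $\pi_0(x)=y$ then $\varrho(\pi_0)\Pi_x=\Pi_y\varrho(\pi_0)$. So Schur
orthogonality on the coset $\pi_0\Stab(x)$ gives
$$
\E[ff'\mid\pi(x)=y]=\frac{\ip{\Pi_xa\Pi_y}{\Pi_xa'\Pi_y}}{\dim\nu^-}
=\frac{\ip a{a'}}{\dim\nu^-},
$$
whereas $\E[ff']=\ip a{a'}/\dim\nu$. If $f'$ lies in another component of level
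$j$, then both sides of (4) vanish by orthogonality.
\proofbox

\section{Recorded Graphs}\label{se:recorded}

In this section we make the adjacency matrix into a single operator and compute
its quadratic form on low levels.

Let $\cF$ be the space of functions assigning to each $G\in\cgnd$ a real
$n\times n$ matrix $F(G)$, with $\ip F{F'}=\E\,\Tr(F^{\rm T}F')$. Write $F(G,x)$
for row $x$ of $F(G)$. Define
$$
(U_sF)(G,x)=F(G,s(x)),\qquad A=\sum_{s\in\Pi}U_s,\qquad
(\Av F)(G,x)=\frac1n\sum_yF(G,y).
$$
Each $U_s$ is an isometry with inverse $U_{s^{-1}}$, and $A$ multiplies $F(G)$ by
the adjacency matrix of $G$. The subspace $\cF_0=\ker\Av$ is invariant under $A$.

Taking levels in each of the $r$ permutations, we get
$F=\sum_\bj F_\bj$, where $\bj=(j_1,\ldots,j_r)$ is the {\em multilevel}. The
{\em level} is $j=j_1+\cdots+j_r$. We write $F_j$ for the part of $F$ of level
$j$, and $N$ for the operator that multiplies $F_j$ by $j$. Call $F$ {\em low} if
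$F_j=0$ for all $j>\sqrt n$. Put
$$
\eta_j=(j+1)/n,\qquad \cN(F)=\sum_j\eta_j\|F_j\|^2 .
$$
For $s=\pi_i$, let $P_s$ act on each $F(\cdot,x)$ as $P_x$ in the variable
$\pi_i$. For $s=\pi_i^{-1}$, use $P'_x$ instead. The $d$ projections $P_s$ commute
with each other and preserve multilevels.

\begin{lemma}\label{lm:tridiagonal}
Let $s=\pi_i^{\pm1}$. The operators
$$
U_s^+=P_sU_s(1-P_{s^{-1}}),\qquad U_s^-=(1-P_s)U_sP_{s^{-1}}
$$
respectively raise and lower $j_i$ by one, and fix the other levels. The
operators $P_sU_sP_{s^{-1}}$ and $W_s=(1-P_s)U_s(1-P_{s^{-1}})$ preserve
multilevels. If $F\in\cF_0$ has level $j\le\sqrt n$, then
$$
\|W_sF\|^2+|\ip F{W_sF}|\le C\eta_j\|F\|^2 .
$$
\end{lemma}
\proof By symmetry take $s=\pi_i$, so that
$(U_sF)(\cdot,x)=\sum_y1_{\pi_i(x)=y}F(\cdot,y)$. The set $\{\pi_i(x)=y\}$ is
invariant under $\Stab(x)$ on the right and under $\Stab(y)$ on the left, and on
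this set the two actions have the same isotypic components. Hence $U_s$ carries
each eigenspace of $j_i-P_{s^{-1}}$ to the corresponding eigenspace of $j_i-P_s$.
This gives the statements about levels.

By Lemma~\ref{lm:rep}(4), on level $j$ we have
$W_s=\theta(1-P_s)\Av(1-P_{s^{-1}})$, where $\theta$ acts on $\cL_\nu$ as the
scalar $\dim\nu/\dim\nu^-\le2$. For $F\in\cF_0$ we have
$\Av(1-P_s)F=-\Av P_sF$. By Cauchy--Schwarz and Lemma~\ref{lm:rep}(3),
$$
\|\Av P_sF\|^2=\frac1n\Bigl\|\sum_xP_xF(\cdot,x)\Bigr\|^2\le2\eta_j\|F\|^2 .
$$
The same holds for $s^{-1}$, and both bounds follow.
\proofbox

\begin{definition}
The {\em record} of $F$ is the array
$$
\widehat F(\Gamma,x)=\E\bigl[F_{\bj(\Gamma)}(G,x)\bigm|\Gamma\subset G\bigr].
$$
Arrays have the inner product
$\ip\phi{\phi'}=\sum_\Gamma p(\Gamma)\sum_x\phi(\Gamma,x)\cdot\phi'(\Gamma,x)$, and
we write $\phi_\Gamma=\phi(\Gamma,\cdot)$. Let $I_s$ multiply an array by the
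indicator that $(x,s)$ is used in $\Gamma$. Let
$$
(a_s\phi)(\Gamma,x)=\avg_y\phi\bigl(\Gamma+(x,s,y),y\bigr)
$$
if $(x,s)$ is free in $\Gamma$, and $(a_s\phi)(\Gamma,x)=0$ otherwise.
\end{definition}
By (\ref{eq:p}) we have $\|a_s\|\le1$. Conditioning on $\Gamma$ kills every
component whose multilevel exceeds $\bj(\Gamma)$ in some coordinate. This has two
consequences. First, records are {\em harmonic}: for free $(x,s)$ and any $v$,
\begin{equation}\label{eq:harmonic}
\avg_y\widehat F\bigl(\Gamma+(x,s,y),v\bigr)=0 .
\end{equation}
Second,
\begin{equation}\label{eq:annihilate}
\widehat{U_s^-F}=a_s\widehat F .
\end{equation}
Indeed, if $F$ has multilevel $\bj(\Gamma)$ with $j_i$ raised by one, then both
sides at $(\Gamma,x)$ equal $\E[F(G,s(x))\mid\Gamma\subset G]$.

Now let $F$ have multilevel $\bj$ and level $j\le\sqrt n$, and let $F'\in\cF$ be
arbitrary. Parts (1) and (2) of Lemma~\ref{lm:rep} say that
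\begin{align}
\sum_{\bj(\Gamma)=\bj}p(\Gamma)\sum_x\widehat F(\Gamma,x)\cdot
\E[F'(G,x)\mid\Gamma\subset G]&=\ip{\kappa F}{F'},\label{eq:iso}\\
\sum_{\bj(\Gamma)=\bj}p(\Gamma)\sum_{x:\,(x,s)\rm\ used}\widehat F(\Gamma,x)\cdot
\E[F'(G,x)\mid\Gamma\subset G]&=\ip{\kappa_sP_sF}{F'},\label{eq:isos}
\end{align}
where $\kappa$ and $\kappa_s$ are within $O(\eta_j)$ of the identity, and
$\kappa_s$ commutes with $P_s$. Thus $F\mapsto\widehat F$ is an isometry on level
$j$ up to a factor $1+O(\eta_j)$. Equation~(\ref{eq:isos}) also shows that $I_s$
kills the record of $(1-P_s)F$. Subtracting (\ref{eq:isos}) from (\ref{eq:iso}),
both applied to the pair $P_sF,P_sF$, we get
\begin{equation}\label{eq:PI}
\bigl\|\widehat{P_sF}-I_s\widehat F\bigr\|^2
=\bigl\|(1-I_s)\widehat{P_sF}\bigr\|^2\le C\eta_j\|F\|^2 .
\end{equation}

\begin{proposition}\label{pr:form}
Let $F\in\cF_0$ be low, and let $\phi=\widehat F$. Then
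$\|F\|^2=\|\phi\|^2+O(\cN(F))$ and $\ip F{AF}=Q(\phi)+O(\cN(F))$, where
$$
Q(\phi)=\sum_\Gamma p(\Gamma)\ip{\phi_\Gamma}{A_\Gamma\phi_\Gamma}
+2\sum_s\ip\phi{a_s\phi}
$$
and $A_\Gamma$ is the adjacency matrix of $\Gamma$.
\end{proposition}
\proof The first claim is (\ref{eq:iso}). Since $U_s^+$ is the adjoint of
$U^-_{s^{-1}}$, the terms of $\ip F{AF}$ that change the level add up to
$2\sum_s\ip F{U_s^-F}$. By (\ref{eq:annihilate}) and (\ref{eq:iso}), this is
$2\sum_s\ip\phi{a_s\phi}+O(\cN(F))$. The other terms are
$$
\ip{F_\bj}{U_sF_\bj}=\ip{P_sF_\bj}{U_sF_\bj}+\ip{F_\bj}{W_sF_\bj}.
$$
The last of these is $O(\eta_j)\|F_\bj\|^2$ by Lemma~\ref{lm:tridiagonal}. Up to
the same error we may replace $P_s$ by $\kappa_sP_s$. Then (\ref{eq:isos}), with
$F'=U_sF_\bj$, gives the sum of $p(\Gamma)\,\phi(\Gamma,x)\cdot\phi(\Gamma,y)$ over
the edges $(x,s,y)$ of the graphs $\Gamma$ with $\bj(\Gamma)=\bj$. Now sum over
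$s$ and $\bj$.
\proofbox

\section{An Inequality for a Single Graph}\label{se:hardy}

In this section we bound from below the Ihara--Bass matrix
$$
M_H=I-\sigma uA_H+u^2({\rm Deg}_H-I)
$$
of a graph $H$, where ${\rm Deg}_H$ is the diagonal matrix of degrees.

If $H$ is connected and not supercritical, then $M_H$ is positive definite. To see
this, let $\mathsf B$ be the non-backtracking matrix. The formula of Ihara and Bass
\cite{bass} reads
$$
\det(I-t\mathsf B)=(1-t^2)^{\ord(H)}\det\bigl(I-tA_H+t^2({\rm Deg}_H-I)\bigr).
$$
So the symmetric matrix on the right is nonsingular for $|t|\le u$, and it is the
identity at $t=0$.

Set
$$
K_1=8(K+3),\qquad D=\lceil10\log\log n\rceil ,
$$
so that $u^D\le(\log n)^{-5}$. Choose integers
$4=\Lambda_0<\Lambda_1<\cdots<\Lambda_{3K_1}$ as follows. Given $\Lambda_i$, let
$0<c_i\le\min\{1/4,(1-u)^2\}$ be a lower bound for the eigenvalues of $M_H$, for
both signs and all of the finitely many connected, non-supercritical $H$ with
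$|H|\le3K_1\Lambda_i$. Then take $\Lambda_{i+1}$ so large that
$12K_1u^{\Lambda_{i+1}-2}\le c_i/4$. Finally put $R=3K_1\Lambda_{3K_1}$. This is
the $R$ of Theorem~\ref{th:free}.

\begin{definition}
A {\em small tangle} is a supercritical tangle with at most $R$ edges. A pruned
graph, $H$, is {\em dense} if $\ord(H)\ge K_1$ and $|H|\le3D\,\ord(H)$. For a
partial graph $\Gamma$, let $B(\Gamma)$ be the set of vertices that lie in a small
tangle or in a dense subgraph of $\Gamma$. For a vector-valued function $f$ on
$[n]$, let
$$
\cS_\Gamma(f)=\ip f{M_\Gamma f}+d\sum_{x\in B(\Gamma)}|f(x)|^2 .
$$
\end{definition}
Note that every vertex of $B(\Gamma)$ has degree at least two.

\begin{lemma}\label{lm:hardy}
For every partial graph $\Gamma$ and every $f$ the following hold.
\begin{enumerate}
\item $\sum_x|f(x)|^2\le C(\log n)^2\,\cS_\Gamma(f)$.
\item Let $Y$ be a multiset of vertices such that each ball of radius $t\le D$ in
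$\Gamma$ contains at most $C_0(t+1)$ points of $Y$. Then
$\sum_{y\in Y}|f(y)|^2\le CC_0\,\cS_\Gamma(f)$.
\end{enumerate}
\end{lemma}
\proof We shall construct a rooted spanning forest in $\Gamma$, with parent map
$\pa$, such that
\begin{equation}\label{eq:forest}
\cS_\Gamma(f)\ge c\|m\|^2,\qquad\mbox{where } m(v)=f(v)-\sigma uf(\pa\,v)
\end{equation}
and $m=f$ at the roots. For any such forest we have
$f(v)=\sum_{t\ge0}(\sigma u)^tm(\pa^tv)$, the sum stopping at the root. A vertex
has at most $\min\{dq^{t-1},n\}$ descendants in generation $t$. Therefore
\begin{equation}\label{eq:fm}
|f(v)|^2\le2\|m\|^2,\qquad
\|f\|\le\sum_{t\ge0}\min\{2,u^t\sqrt n\}\,\|m\|\le C\log n\,\|m\| .
\end{equation}
So (\ref{eq:forest}) implies (1). If we stop the expansion of $f(y)$ after $D$
steps, we get
$$
\Bigl(\sum_{y\in Y}|f(y)|^2\Bigr)^{1/2}
\le\sum_{t<D}u^t\sqrt{C_0(t+1)}\,\|m\|+u^D\sqrt{C_0(D+1)}\,\|f\|
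\le C\sqrt{C_0}\,\|m\|,
$$
so (\ref{eq:forest}) implies (2) as well.

It remains to construct the forest. An edge from $a$ to $b$ contributes
\begin{equation}\label{eq:edge}
u^2|f(a)|^2+u^2|f(b)|^2-2\sigma u\,f(a)\cdot f(b)
\end{equation}
to $\ip f{M_\Gamma f}$, and this is at least $-|f(a)|^2$. So the last term of
$\cS_\Gamma$ pays for deleting all edges that meet $B(\Gamma)$. We may therefore
assume that $\Gamma$ has no small tangle and no dense subgraph.

We take $\Gamma$ apart by two kinds of step. The first deletes a leaf, $y$, and
makes its neighbour its parent. This lowers the quadratic form by exactly
$|m(y)|^2$.

The second deletes the interior of a beaded path $v_0,\ldots,v_\ell$ with
$\ell\ge4$. Let $a,b$ be the ends of a middle edge. Give each interior vertex, as
parent, its neighbour in the direction leading away from this edge. The form then
goes down by the sum of $|m|^2$ over the interior, plus (\ref{eq:edge}). The
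quantity (\ref{eq:edge}) is at least $-u(1-u)(|f(a)|^2+|f(b)|^2)$. If $a=v_i$,
then $2i\ge\ell-2$ and
$$
|f(a)|^2\le\frac2{1-u^2}\sum_{t=1}^i|m(v_t)|^2+2u^{2i}|f(v_0)|^2,
$$
and similarly for $b$. Since $2u/(1+u)<3/4$, the form goes down by at least
\begin{equation}\label{eq:ear}
\frac14\sum_{t=1}^{\ell-1}|m(v_t)|^2-u^{\ell-2}\bigl(|f(v_0)|^2+|f(v_\ell)|^2\bigr).
\end{equation}

First delete leaves, and interiors of beaded paths of length $D$, for as long as
possible. What remains consists of isolated vertices, cycles, and a pruned graph
$H$ whose components have positive order. By (\ref{eq:degrees}), $H$ has at most
$3\,\ord(H)$ maximal beaded paths, and each is shorter than $D$. As $H$ is not
dense, $\ord(H)<K_1$. Hence for some $i<3K_1$ none of these paths has its length
in $(\Lambda_i,\Lambda_{i+1}]$.

Now delete the interiors of the maximal beaded paths of $H$ that are longer than
$\Lambda_{i+1}$, and make all remaining vertices roots. What is left of $H$ has at
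most $3K_1\Lambda_i\le R$ edges, so none of its components is supercritical. On
cycles and isolated vertices, $M$ is at least $(1-u)^2$. Thus $M$ is at least
$c_i$ on the remaining graph. Adding up the steps, we obtain
$$
\ip f{M_\Gamma f}\ge c_i\|m\|^2-du^{D-2}\|f\|^2
-6K_1u^{\Lambda_{i+1}-2}\max_v|f(v)|^2 .
$$
By (\ref{eq:fm}) the right side is at least $c_i\|m\|^2/2$. This proves
(\ref{eq:forest}).
\proofbox

\section{The Main Inequality}\label{se:main}

In this section we bound $A$ on low levels. Let
$$
\cT(F)=\sum_\Gamma p(\Gamma)\sum_{x\in B(\Gamma)}|\widehat F(\Gamma,x)|^2,
\qquad \omega=u^{-1}-u-n^{-1/3}.
$$

\begin{theorem}\label{th:inequality}
There is a constant $C_1$ such that every low $F\in\cF_0$ satisfies
$$
\cB_\sigma(F):=\ip F{(\rho-\sigma A)F}+C_1\cN(F)+d\sqrt q\,\cT(F)
\ge\omega\|\E F\|^2 .
$$
\end{theorem}
\proof Let $\phi=\widehat F$, so that $\phi_\emptyset=\E F$. For a quantity $h$
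depending on a partial graph $\Gamma$ and a directed edge $e=(x,s,y)$ of $\Gamma$,
write
\begin{equation}\label{eq:bracket}
\es h=\sum_\Gamma p(\Gamma)\sum_eh(\Gamma,e)
=\sum_{\Gamma'}p(\Gamma')\sum_{(x,s)\rm\ free}\avg_yh(\Gamma'+e,e);
\end{equation}
the second equality is (\ref{eq:p}). Put
$$
\alpha_e=(a_s\phi)(\Gamma-e,x),\qquad \partial_ef=f(\Gamma,y)-\sigma uf(\Gamma,x),
\qquad\|\alpha\|^2=\sum_s\|a_s\phi\|^2 .
$$
In the last expression of (\ref{eq:bracket}), $\alpha_e$ does not depend on $y$.
By harmonicity, (\ref{eq:harmonic}), both $\phi(\Gamma'+e,x)$ and $\alpha_{\bar e}$
have average zero over $y$. Therefore
\begin{equation}\label{eq:three}
\es{|\alpha_e|^2}=\es{\alpha_e\cdot\partial_e\phi}=\|\alpha\|^2,\qquad
\es{\alpha_e\cdot\alpha_{\bar e}}=0 .
\end{equation}

\medskip\noindent{\em Step 1: completing two squares.}
Let $\cZ=\sum_s\|a_s\phi-\sigma u(1-I_s)\phi\|^2$. A vertex $x$ has $d-\deg x$ free
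letters, and $u^2d=1+u^2$. Expanding $\cZ$ therefore gives
\begin{equation}\label{eq:square1}
u\bigl(\rho\|\phi\|^2-\sigma Q(\phi)\bigr)
=\sum_\Gamma p(\Gamma)\ip{\phi_\Gamma}{M_\Gamma\phi_\Gamma}-\|\alpha\|^2+\cZ .
\end{equation}

Call $e$ {\em outer} if its head is a leaf of $\Gamma$, and {\em inner} otherwise.
Let $\psi(\Gamma,y)=\alpha_e$ if $y$ is the head of an outer edge $e$, and let
$\psi(\Gamma,y)=0$ if $y$ is not a leaf. Put $f=\phi-\psi$. At the head of an outer
edge $e$ we have $(M_\Gamma\phi_\Gamma)(y)=\partial_e\phi$, and likewise for
$\psi$. Hence
$$
\ip{\phi_\Gamma}{M_\Gamma\phi_\Gamma}=\ip{f_\Gamma}{M_\Gamma f_\Gamma}
+\sum_{e\rm\ outer}\alpha_e\cdot(2\partial_e\phi-\partial_e\psi).
$$
Also
$\partial_e\psi=1_{e\rm\ outer}\,\alpha_e-\sigma u1_{\bar e\rm\ outer}\,\alpha_{\bar e}$.
Sum over $\Gamma$, and use (\ref{eq:three}) to pass from outer edges to inner
ones. The result is
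\begin{align*}
\sum_\Gamma p(\Gamma)\ip{\phi_\Gamma}{M_\Gamma\phi_\Gamma}-\|\alpha\|^2
={}&\sum_\Gamma p(\Gamma)\ip{f_\Gamma}{M_\Gamma f_\Gamma}
-2\es{1_{e\rm\ inner}\,\alpha_e\cdot\partial_ef}\\
&+\es{1_{e\rm\ inner}|\alpha_e|^2}
-\sigma u\es{1_{e,\bar e\rm\ inner}\,\alpha_e\cdot\alpha_{\bar e}} .
\end{align*}
The second line is non-negative by Cauchy--Schwarz. Let
$\cS=\sum_{\Gamma\ne\emptyset}p(\Gamma)\cS_\Gamma(f_\Gamma)$. Since $f=\phi$ on
$B(\Gamma)$, and $M_\emptyset=1-u^2$, equation~(\ref{eq:square1}) now gives
\begin{equation}\label{eq:square2}
u\bigl(\rho\|\phi\|^2-\sigma Q(\phi)\bigr)+d\,\cT(F)
\ge(1-u^2)\|\phi_\emptyset\|^2+\cS+\cZ
-2\es{1_{e\rm\ inner}\,\alpha_e\cdot\partial_ef}.
\end{equation}

It remains to bound the last term. If $e$ is inner, then $y=x$ or $y$ is not
isolated in $\Gamma'=\Gamma-e$. So for given $(\Gamma',x,s)$,
\begin{equation}\label{eq:fraction}
\mbox{the fraction of $y$ for which $e$ is inner is at most $C\eta_{|\Gamma'|}$.}
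\end{equation}
Also, by Lemma~\ref{lm:hardy}(1),
\begin{equation}\label{eq:crude}
\es{|\partial_ef|^2}\le C(\log n)^2\cS .
\end{equation}
These two facts prove the theorem with a factor $(\log n)^2$ in front of $\cN(F)$.
The next two steps remove this factor.

Let $L=\lceil n^{1/20}\rceil$. If $x$ is a leaf of $\Gamma$, let $\ell(\Gamma,x)$
be the length of the maximal beaded path starting at $x$. Otherwise let
$\ell(\Gamma,x)=0$. Call a maximal beaded path {\em long} if its length is at least
$L$. We divide the inner edges $e=(x,s,y)$ of $\Gamma$ into three classes:
\begin{itemize}
\item[(I)] $\ell(\Gamma-e,x)<2L$;
\item[(II)] $\ell(\Gamma-e,x)\ge2L$, and every long path of $\Gamma$ that comes
within distance $2D+2$ of $y$ contains $y$;
\item[(III)] all others.
\end{itemize}

\medskip\noindent{\em Step 2: class (I).}
Let $\Theta^2=\|f\|^2+\cZ$, and put
$$
\mu_t=\|1_{\ell\le t}\,\phi\|,\qquad
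\mu'_t=\Bigl(\sum_s\|1_{\ell\le t}\,a_s\phi\|^2\Bigr)^{1/2}.
$$
Since $\phi=f$ off the leaves, $\mu_0\le\Theta$. Since $u^2(d-\deg x)$ is at most
$1$ for a non-isolated vertex and at most $2$ for an isolated one, we have
$$
\mu'_t\le\sqrt\cZ+\mu_t+\mu_0\le\mu_t+2\Theta .
$$
If $e$ is outer and $\ell(\Gamma,y)\le t+1$, then $\ell(\Gamma-e,x)\le t$. So
(\ref{eq:bracket}) gives $\|1_{\ell\le t+1}\psi\|\le\mu'_t$, and hence
$\mu_{t+1}\le\mu_t+3\Theta$. It follows that $\mu'_{2L}\le9L\Theta$. As $F$ is low,
(\ref{eq:fraction}) gives
$$
\es{1_{\rm I}|\alpha_e|^2}\le Cn^{-1/2}L^2\Theta^2\le Cn^{-2/5}\Theta^2 .
$$
By Lemma~\ref{lm:hardy}(1) we have
$\Theta^2\le C(\log n)^2(\|\phi_\emptyset\|^2+\cS+\cZ)$. With (\ref{eq:crude}) we
conclude that
\begin{equation}\label{eq:classI}
2\bigl|\es{1_{\rm I}\,\alpha_e\cdot\partial_ef}\bigr|
\le\cS/4+un^{-1/3}\bigl(\|\phi_\emptyset\|^2+\cS+\cZ\bigr).
\end{equation}

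\medskip\noindent{\em Step 3: classes (II) and (III).}
If $\ell(\Gamma-e,x)\ge2L$, then $y$ lies on a long path of $\Gamma$. Indeed, let
$x=v_0,v_1,\ldots,v_{2L}$ be beaded in $\Gamma-e$. If $y=v_i$ with $i<L$, then
$v_i,\ldots,v_{2L}$ is beaded in $\Gamma$. Otherwise $y,v_0,\ldots,v_L$ is.

Fix $\Gamma$, and let $Y$ be the multiset of heads and tails of its edges of class
(II). Consider a ball of radius $t\le D$, and suppose that it contains an end of
such an edge, with head $y_0$. Then the head of any other class (II) edge with an
end in the ball lies on a long path that comes within $2D+2$ of $y_0$, and so
contains $y_0$. There are at most $d$ such paths. Each has $O(t+1)$ vertices in a
ball of radius $t+1$, since it can be entered only at its ends. So
Lemma~\ref{lm:hardy}(2) applies to $Y$. With (\ref{eq:fraction}) we get
\begin{equation}\label{eq:classII}
\es{1_{\rm II}|\partial_ef|^2}\le C\cS,\qquad
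\es{1_{\rm II}|\alpha_e|^2}\le C\cN(F).
\end{equation}

Now let $e$ be of class (III), and let $\Gamma'=\Gamma-e$. Some long path of
$\Gamma$ avoids $y$ and has an end, $z$, of degree at least three within distance
$2D+2$ of $y$. This path also avoids $x$, so it is a long path of $\Gamma'$. A
shortest path from $y$ to $z$ cannot use $\bar e$, for it would then run along
$v_0,v_1,\ldots$ and end at a vertex of degree two. Hence $y$ is within distance
$2D+2$, in $\Gamma'$, of one of the at most $2|\Gamma'|/L$ ends of long paths of
$\Gamma'$. The number of such $y$ is at most
$2|\Gamma'|d^{2D+3}/L\le|\Gamma'|/(\log n)^2$. Therefore
$$
\es{1_{\rm III}|\alpha_e|^2}\le C\cN(F)/(\log n)^2 .
$$
Together with (\ref{eq:crude}) and (\ref{eq:classII}), this gives
\begin{equation}\label{eq:classIII}
2\bigl|\es{(1_{\rm II}+1_{\rm III})\,\alpha_e\cdot\partial_ef}\bigr|
\le\cS/4+C\cN(F).
\end{equation}

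By (\ref{eq:classI}) and (\ref{eq:classIII}), the right side of (\ref{eq:square2})
is at least $u\omega\|\phi_\emptyset\|^2-C\cN(F)$. Divide by $u$ and apply
Proposition~\ref{pr:form}.
\proofbox

\section{Recorded Tangles and Actual Tangles}\label{se:tangles}

The term $\cT(F)$ concerns subgraphs of the recorded graph, $\Gamma$, whereas
Theorem~\ref{th:free} concerns subgraphs of $G$. In this section we compare the
two.

\subsection{Differences}

Consider first one permutation. Let $X=\{x_1,\ldots,x_j\}$ with $j\le n/4$. For
distinct points $\vec z=(z_1,\ldots,z_j)$ outside $X$, put
$$
\nabla_{X,\vec z}=\prod_{a=1}^j\bigl(1-\cR_{(x_a\,z_a)}\bigr),\qquad
\nabla_X=\avg_{\vec z}\nabla_{X,\vec z}.
$$
For $\Gamma$ with domain $X$, let $\widetilde f(\Gamma)$ be the value of
$Q_X\nabla_Xf$ on the event $\Gamma\subset G$. For $r$ permutations we apply these
operators in each variable, and we define $\widetilde F(\Gamma,x)$ by applying them
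to $F(\cdot,x)$.

\begin{lemma}\label{lm:difference}
The value $\widetilde F(\Gamma,x)$ depends only on $F_{\bj(\Gamma)}$, and
$\|\widetilde F-\widehat F\|^2\le C\cN(F)$ for low $F$. Moreover, for any function
$f$ of $G$ and any partial graph $H$ with $h\le\sqrt n$ edges,
\begin{equation}\label{eq:recorded}
\sum_{\Gamma\supset H,\ |\Gamma|\le\sqrt n}p(\Gamma)|\widetilde f(\Gamma)|^2
\le C4^h\sum_{H'\subset H}n^{|H'|-h}\;\E\bigl[1_{H'}|f|^2\bigr],
\end{equation}
where $H'$ runs over the sets of edges of $H$.
\end{lemma}
\proof We give the proof for one permutation. For $r$ permutations the same steps
are carried out in each variable.

The operator $Q_X$ kills levels above $j$. The operator $\nabla_{X,\vec z}$ kills
levels below $j$, because a domain with fewer than $j$ points misses one of the
pairs $\{x_a,z_a\}$. Both preserve levels, so we may assume that $f$ has level $j$.
For $S\subset X$, let $\Gamma^S$ be $\Gamma$ with the tail $x_a$ moved to $z_a$ for
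each $x_a\in S$. Then
$$
\widetilde f(\Gamma)=\sum_{S\subset X}(-1)^{|S|}\avg_{\vec z}\widehat f(\Gamma^S).
$$
The new tails avoid $X\setminus S$ and also avoid $S$. Express the second condition
by inclusion/exclusion over the set $T\subset S$ of points required to be occupied.
If $T\ne S$, one tail ranges over all available points, and the sum vanishes by
(\ref{eq:harmonic}). Only $T=S$ survives, so
$$
\widetilde f(\Gamma)=\sum_{S\subset X}\frac{(n-j-|S|)!}{(n-j)!}
\sum_{g\in\Sym(S)}\widehat f(\Gamma g),
$$
where $\Gamma g$ is $\Gamma$ with its tails permuted by $g$. The term $S=\emptyset$
is $\widehat f(\Gamma)$. The other coefficients add up to at most
$\sum_{t\ge1}(j/(n-j))^t=O(j/n)$. By Lemma~\ref{lm:rep}(1), this proves the first
two claims. It also gives
\begin{equation}\label{eq:bessel}
\sum_{|X|\le n/4}\|Q_X\nabla_Xf\|^2\le C\|f\|^2
\end{equation}
for all $f$. This is an inequality in the group algebra, so it holds in every
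orthogonal representation of $S_n$.

Let $X_0$ be the domain of $H$. The left side of (\ref{eq:recorded}) is the sum of
$\|1_HQ_X\nabla_Xf\|^2$ over $X\supset X_0$ with $|X|\le\sqrt n$. In $\nabla_X$,
choose first the partners, $\vec z$, of $X_0$. Let $V$ be the complement of
$X_0\cup\vec z$, and let $X'=X\setminus X_0$. A superscript $V$ will denote our
operators for the group $\Sym(V)$. Then $\nabla_X$ is the average of
$\nabla^V_{X'}\nabla_{X_0,\vec z}$ over the at least $(n/2)^h$ choices of $\vec z$
that avoid $X$. Also $Q_X=Q_XQ^V_{X'}$, and multiplication by $1_H$ commutes with
$Q_X$ and with the action of $\Sym(V)$. By convexity,
$$
\|1_HQ_X\nabla_Xf\|^2\le(2/n)^h\sum_{\vec z\rm\ avoiding\ \it X}
\bigl\|Q^V_{X'}\nabla^V_{X'}\,1_H\nabla_{X_0,\vec z}f\bigr\|^2 .
$$
Sum over $X'$, using (\ref{eq:bessel}) for $\Sym(V)$. The total is at most
$$
C(2/n)^h\sum_{\vec z}\|1_H\nabla_{X_0,\vec z}f\|^2
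\le C(4/n)^h\sum_{S\subset X_0}\sum_{\vec z}\E\bigl[1_{H^S}|f|^2\bigr].
$$
Let $H'$ consist of the edges of $H$ whose tails are not in $S$. On the event
$H^S\subset G$, the partners of the points of $S$ are determined by $G$. Hence
$\sum_{\vec z}1_{H^S}\le n^{|H'|}1_{H'}$, and (\ref{eq:recorded}) follows.
\proofbox

\subsection{Bounding the Tangle Term}

Let $\cyc(G)$ be the number of edges of $G$ that lie on a cycle of length at most
$R$.

\begin{lemma}\label{lm:cycles}
For any function $f$ of $G$ we have $\E[\cyc\cdot|f|^2]\le C\ip f{(N+1)f}$.
\end{lemma}
\proof Let $G'=G^{i,a,b}$ be obtained by composing $\pi_i$ on the right with the
transposition $(a\,b)$. Suppose the edge from $a$ to $\pi_i(a)$ lies on a cycle of
length at most $R$, and let $b$ be one of the at least $n/2$ vertices at distance
more than $R$ from $a$. The rest of the cycle survives in $G'$, so $a$ and $b$ are
within distance $R$ in $G'$. A given $G'$ therefore arises from at most $Cn$ such
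triples $(i,a,b)$. Summing $|f(G)|^2\le2|f(G)-f(G')|^2+2|f(G')|^2$ over the
triples, we get
$$
\frac n2\,\E[\cyc\cdot|f|^2]\le2\sum_{i,a,b}\E|f(G)-f(G^{i,a,b})|^2+Cn\,\E|f|^2 .
$$
The operator $\sum_{a,b}(1-\cR_{(a\,b)})$ is central. Its eigenvalue on a component
of level $j$ is at most $4nj$, as we see by testing it on a function of $\pi|_X$
with $|X|=j$. So the sum on the right is at most $Cn\ip f{Nf}$.
\proofbox

Let $b(G,x)$ be the number of small tangles of $G$ that contain $x$. This is
bounded by a constant. We also write $b$ for the corresponding multiplication
operator on $\cF$. Let $\|F\|_\infty^2=\max_G\Tr\,F(G)^{\rm T}F(G)$.

\begin{proposition}\label{pr:tangle}
Let $0\le w_j\le1$, with $w_j=0$ for $j>\sqrt n$. For $F\in\cF$ put
$wF=\sum_jw_jF_j$. Then
$$
\cT(wF)\le C\|b\,wF\|^2+C\cN(wF)+n^{-K_1/4}\|F\|_\infty^2 .
$$
\end{proposition}
\proof By Lemma~\ref{lm:difference} we may replace the record of $wF$ by
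$\widetilde{wF}$, at the cost of a factor $2$ and a term $C\cN(wF)$. We treat dense
subgraphs and small tangles separately.

For dense subgraphs we use $|\widetilde{wF}|\le|\widetilde F|$, and apply
(\ref{eq:recorded}) to $F$. Since $p(H')\le(2/n)^{|H'|}$, a dense graph $H$ with
$h\le\sqrt n$ edges contributes at most $C(12/n)^h\|F\|_\infty^2$. The number of
$H$ with $v$ vertices and $h=v+k$ edges is at most
$$
\binom nv\binom{rv^2}h\le C^hn^vv^k .
$$
Here $v\le\sqrt n$, $k\ge K_1$ and $h\le3Dk$. So the total is at most
$$
\sum_{k\ge K_1}3Dk\,C^{3Dk}n^{-k/2}\,\|F\|_\infty^2\le n^{-K_1/3}\|F\|_\infty^2 ,
$$
because $C^D$ is a power of $\log n$.

For small tangles we apply (\ref{eq:recorded}) to each $(wF)(\cdot,x)$. This gives
the bound $C\,\E\sum_x\Omega(G,x)|(wF)(G,x)|^2$, where
$$
\Omega(G,x)=\sum_{H\ni x}\ \sum_{H'\subset H}n^{|H'|-|H|}\,1_{H'}
$$
and $H$ runs over the small tangles that are partial graphs. We claim that
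\begin{equation}\label{eq:Omega}
\Omega(G,x)\le b(G,x)+C(1+\cyc(G))/n .
\end{equation}
The terms with $H'=H$ give $b(G,x)$. For the others, fix one of the finitely many
labelled isomorphism types of $(H,H',x)$, and let $H'$, as a spanning subgraph of
$H$, have $k$ components. Then $|H|-|H'|\ge k-1$. A labelled connected graph is
placed in $G$ by choosing the image of one vertex, so $H'$ has at most $n^{k-1}$
placements with $x$ fixed. This suffices if $|H|-|H'|\ge k$.

If $|H|-|H'|=k-1$, the missing edges join the components in the pattern of a tree.
Some component not containing $x$ then meets just one missing edge. Since $H$ is
pruned, this component contains a cycle, and so it has at most $C\cyc(G)$
placements. This proves (\ref{eq:Omega}). Since $b\le b^2$, the proposition follows
from Lemma~\ref{lm:cycles}.
\proofbox

\section{A Trial Function}\label{se:trial}

In this section we construct a function for which Theorem~\ref{th:inequality} is
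nearly an equality.

Let $F^{(0)}$ be the constant function whose value is $(n-1)^{-1/2}$ times the
orthogonal projection onto the vectors with sum zero. It is a unit vector of
$\cF_0$. Let $A^+=\sum_sU_s^+$ be the part of $A$ that raises the level; it
preserves $\cF_0$. Define
$$
\beta_\ell=\|A^+F^{(\ell)}\|,\qquad F^{(\ell+1)}=A^+F^{(\ell)}/\beta_\ell .
$$
Thus $F^{(\ell)}$ is a unit vector of level $\ell$, and
$\ip{F^{(\ell+1)}}{AF^{(\ell)}}=\beta_\ell$.

\begin{lemma}\label{lm:jacobi}
For $\ell+1\le\sqrt n$ we have $\cT(F^{(\ell)})\le C\eta_\ell$ and
$\beta_\ell^2\ge q-C\eta_\ell$. Also $\beta_0^2\ge d-C/n$.
\end{lemma}
\proof Let $F\in\cF_0$ be a unit vector of level $\ell$. We first show that for
distinct $s,t\in\Pi$,
\begin{equation}\label{eq:fresh}
\|P_tU_s^+F\|^2\le C\eta_\ell .
\end{equation}
By duality it is enough to bound $U^-_{s^{-1}}P_t$ on level $\ell+1$. By
(\ref{eq:annihilate}), (\ref{eq:iso}) and (\ref{eq:PI}), it is enough to bound
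$a_{s^{-1}}I_t$ on arrays of that level. But $(y,t)$ can be used in
$\Gamma+(x,s^{-1},y)$ only if $y=x$ or $y$ is not isolated in $\Gamma$. This is a
fraction $O(\eta_\ell)$ of all $y$, so Cauchy--Schwarz gives (\ref{eq:fresh}).

Since $U_s$ is an isometry, Lemma~\ref{lm:tridiagonal} gives
$$
\|U_s^+F\|^2=\|(1-P_{s^{-1}})F\|^2-\|W_sF\|^2\ge1-\|P_{s^{-1}}F\|^2-C\eta_\ell .
$$
The projections commute, and $U_s^+=P_sU_s^+$. So for $s\ne t$,
$$
\ip{U_s^+F}{U_t^+F}=\ip{P_tU_s^+F}{P_sU_t^+F}=O(\eta_\ell).
$$
Therefore
\begin{equation}\label{eq:beta}
\|A^+F\|^2\ge d-\sum_s\|P_sF\|^2-C\eta_\ell .
\end{equation}
Equation~(\ref{eq:fresh}) also gives $\|P_tP_{t'}A^+F\|^2\le C\eta_\ell$ for
$t\ne t'$, since each $s$ differs from $t$ or from $t'$.

Now $P_sF^{(0)}=0$, which gives the bound on $\beta_0$. Suppose inductively that
$\beta_{\ell-1}\ge1$. Then $\|P_tP_{t'}F^{(\ell)}\|^2\le C\eta_\ell$, with $C$
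independent of $\ell$. Since $\sum_sP_s\le1+\sum_{t\ne t'}P_tP_{t'}$,
equation~(\ref{eq:beta}) gives $\beta_\ell^2\ge q-C\eta_\ell\ge1$. Finally, a
vertex of $B(\Gamma)$ uses at least two letters. So by (\ref{eq:PI}), applied twice,
$$
\cT(F^{(\ell)})\le\sum_{t\ne t'}\bigl\|I_tI_{t'}\widehat{F^{(\ell)}}\bigr\|^2
\le C\eta_\ell .
$$
\proofbox

Let $\cB'_\sigma(F)=\cB_\sigma(F)-\omega\|\E F\|^2$. By
Theorem~\ref{th:inequality}, this is a non-negative quadratic form on the low
functions of $\cF_0$.

\begin{proposition}\label{pr:trial}
Let $n^{-1/3}\le\gamma\le1$ and $k=\lceil1/\gamma\rceil$. There is a
$T_\sigma\in\cF_0$, with no part of level above $k$, such that
$\E T_\sigma=\sqrt{q/d}\,F^{(0)}$ and
$$
\|T_\sigma\|^2\le C/\gamma,\qquad
\cN(T_\sigma)+\cT(T_\sigma)+\cB'_\sigma(T_\sigma)\le C\gamma .
$$
\end{proposition}
\proof Let $t_0=\sqrt{q/d}$, and let $t_\ell=1-(\ell-1)/k$ for $1\le\ell\le k+1$.
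Put $T_\sigma=\sum_{\ell=0}^k\sigma^\ell t_\ell F^{(\ell)}$. The bound on the norm
is clear. By Lemma~\ref{lm:jacobi},
$\cN(T_\sigma)+\cT(T_\sigma)\le Ck^2/n\le C\gamma$.

When we average over the two signs, the terms $\ip{F^{(\ell)}}{AF^{(\ell)}}$
cancel. Thus
\begin{align*}
\frac12\sum_\sigma\ip{T_\sigma}{(\rho-\sigma A)T_\sigma}
&=\rho\sum_{\ell=0}^kt_\ell^2-2\sum_{\ell=0}^{k-1}\beta_\ell t_\ell t_{\ell+1}\\
&\le(u^{-1}-u)t_0^2+\sqrt q\sum_{\ell=1}^k(t_\ell-t_{\ell+1})^2+Ck^2/n .
\end{align*}
In the last step we used Lemma~\ref{lm:jacobi} and the identity
$(\rho-u^{-1}+u)t_0^2-2\sqrt d\,t_0t_1+\sqrt q\,t_1^2=0$. It follows that
$\cB'_+(T_+)+\cB'_-(T_-)\le C\gamma$. Both terms are non-negative, so each is at
most $C\gamma$.
\proofbox

\section{Finishing the $\cgnd$ Proof}\label{se:finish}

In this section we prove Theorems~\ref{th:free} and \ref{th:main}. We fix $\sigma$
and drop it from $\cB$, $\cB'$ and $T$. The same letter will denote a quadratic
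form and its bilinear form.

Let $\gamma$ satisfy $10\le n\gamma^3\le(\log n)^2$, and put
$$
J=\lfloor n\gamma^2\rfloor,\qquad\delta=e^{-\gamma J},\qquad
w_j=\min\bigl\{1,\;10\,(e^{-\gamma j}-\delta)_+\bigr\}.
$$
Then $J\le\sqrt n$. We have $w_j=0$ for $j\ge J$, and $w_j=1$ for
$j\le\lceil1/\gamma\rceil+1$. Also
\begin{equation}\label{eq:slow}
|w_i-w_j|\le C\gamma(w_j+\delta)\qquad\mbox{whenever }|i-j|\le R .
\end{equation}
Call $F\in\cF_0$ {\em tangle-free} if $F(G)=0$ whenever $G$ contains a small
tangle. Set
$$
\Delta(F)=\delta^2\|F\|^2+n^{1-K_1/4}\|F\|_\infty^2 .
$$

\begin{lemma}\label{lm:commute}
There is a constant $C_2$ such that every tangle-free $F$ satisfies
\begin{align}
\cN(wF)+\cT(wF)&\le C_2\gamma^2\bigl(\|wF\|^2+\Delta(F)\bigr),\label{eq:NT}\\
\cB(wF)&\le\ip{wF}{w(\rho-\sigma A)F}
+C_2\gamma^2\bigl(\|wF\|^2+\Delta(F)\bigr).\label{eq:B}
\end{align}
\end{lemma}
\proof Clearly $\cN(wF)\le\gamma^2\|wF\|^2$. The operator $b$ is bounded. It raises
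the level by at most $R$, since each $b(\cdot,x)$ is a sum of indicators $1_H$ with
$|H|\le R$. Being self-adjoint, it also lowers the level by at most $R$. Since
$bF=0$, equation~(\ref{eq:slow}) gives
$$
\|b\,wF\|^2=\|(bw-wb)F\|^2\le C\gamma^2\bigl(\|wF\|^2+\delta^2\|F\|^2\bigr).
$$
So Proposition~\ref{pr:tangle} gives (\ref{eq:NT}). Since $A$ changes the level by
at most one,
$$
\ip{wF}{wAF}-\ip{wF}{A\,wF}=\sum_j(w_j-w_{j+1})^2\ip{F_j}{AF_{j+1}} .
$$
By (\ref{eq:slow}) this is $O(\gamma^2)(\|wF\|^2+\delta^2\|F\|^2)$. With
(\ref{eq:NT}), and after enlarging $C_2$, we get (\ref{eq:B}).
\proofbox

Put $\epsilon=4C_2\gamma^2$, and let $m\ge2$. Let $V_G$ be the span of the
eigenvectors of $\sigma A_G$ that have sum zero and eigenvalue in
$[\rho+\epsilon,\rho+m\epsilon]$. Call $F$ {\em admissible} if it is tangle-free
and the columns of $F(G)$ lie in $V_G$ for every $G$. The admissible functions form
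an $A$-invariant subspace.

\begin{lemma}\label{lm:agmon}
If $F$ is admissible, then $\|wF\|^2\le\Delta(F)$ and
$$
\ip{F^{(0)}}F^2\le Cm^2\gamma^3\,\Delta(F).
$$
\end{lemma}
\proof For $t\ge0$ let $F^t=\exp\bigl(t(\rho+\epsilon/2-\sigma A)\bigr)F$. This is
admissible, and $\Delta(F^t)\le e^{-\epsilon t}\Delta(F)$. Let $y(t)=\|wF^t\|^2$.
Theorem~\ref{th:inequality} gives $\cB(wF^t)\ge0$, so by (\ref{eq:B}),
$$
y'=2\ip{wF^t}{w(\rho-\sigma A)F^t}+\epsilon y
\ge-\frac\epsilon2\bigl(y+\Delta(F^t)\bigr)+\epsilon y
\ge-\frac\epsilon2e^{-\epsilon t}\Delta(F).
$$
Since $y(t)\to0$ as $t\to\infty$, integration gives $y(0)\le\Delta(F)$. This is the
first claim.

Write $\Delta=\Delta(F)$. The first claim, applied to the admissible function
$(\rho-\sigma A)F$, gives $\|w(\rho-\sigma A)F\|\le m\epsilon\sqrt\Delta$. So
Lemma~\ref{lm:commute} gives
$$
\cB'(wF)\le\cB(wF)\le Cm\gamma^2\Delta,\qquad\cN(wF)+\cT(wF)\le C\gamma^2\Delta .
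$$
Let $T$ be as in Proposition~\ref{pr:trial}. We have $w_j=1$ on all levels of $T$
and of $AT$. Hence
\begin{align*}
\omega\sqrt{q/d}\;\ip{F^{(0)}}F&=\cB(T,wF)-\cB'(T,wF)\\
&=\ip T{w(\rho-\sigma A)F}+C_1\cN(T,wF)\\
&\qquad+d\sqrt q\,\cT(T,wF)-\cB'(T,wF).
\end{align*}
The forms $\cN$, $\cT$ and $\cB'$ are non-negative. By Cauchy--Schwarz and
Proposition~\ref{pr:trial}, each of the four terms is at most
$Cm\gamma^{3/2}\sqrt\Delta$ in absolute value.
\proofbox

\proof {\bf (of Theorem~\ref{th:free})}\ \
Let $F(G)$ be the orthogonal projection onto $V_G$ if $G$ has no small tangle, and
let $F(G)=0$ otherwise. Put $X=\E\,\Tr F$. Then $F$ is admissible, and
$$
\|F\|^2=X,\qquad\|F\|_\infty^2\le n,\qquad\ip{F^{(0)}}F=X/\sqrt{n-1}.
$$
So Lemma~\ref{lm:agmon} gives
$X^2\le Cm^2n\gamma^3\bigl(\delta^2X+n^{2-K_1/4}\bigr)$. Since
$\delta^2\le Ce^{-2n\gamma^3}$ and $K_1=8(K+3)$, it follows that
\begin{equation}\label{eq:window}
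X\le Cm^2e^{-n\gamma^3}+Cm\,n^{-K-1}.
\end{equation}
This bounds the probability that $G$ has no small tangle and that
$\sigma\lambda_i\in[\rho+\epsilon,\rho+m\epsilon]$ for some $i>1$.

Now let $\epsilon\ge0$ be given, and define $\gamma$ by $\epsilon=4C_2\gamma^2$. If
$n\gamma^3<10$, the theorem holds by the choice of $C$. Let $\epsilon_*$ be the
value of $\epsilon$ for which $n\gamma^3=(\log n)^2$. Applying (\ref{eq:window}) at
$\epsilon_*$ with $m=n$ covers all eigenvalues from $\rho+\epsilon_*$ to $d$, with
probability $O(n^{-K})$. If $\epsilon<\epsilon_*$, we also apply (\ref{eq:window})
with $m=2$ at each $2^i\epsilon\le\epsilon_*$, $i\ge0$. These fewer than $n$
intervals contribute at most
$$
C\sum_{i\ge0}\exp(-2^{3i/2}n\gamma^3)+Cn^{-K}\le Ce^{-n\gamma^3}+Cn^{-K}.
$$
Since $n\gamma^3=(4C_2)^{-3/2}n\epsilon^{3/2}$, adding the bounds for the two signs
proves the theorem.
\proofbox

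\proof {\bf (of Theorem~\ref{th:main} and Corollary~\ref{cr:main})}\ \
By (\ref{eq:degrees}), a pruned graph of order $k$ has all degrees at most $2k+2$,
so its $\lird$ is at most $2k+1$. Hence a supercritical tangle has order at least
$\lceil(\sqrt q-1)/2\rceil=\tau$. A fixed graph of order $k$ occurs in $G$ with
probability $O(n^{-k})$, and there are finitely many small tangles. So one of them
occurs with probability $O(n^{-\tau})$. Theorem~\ref{th:free} with $K=\tau$ now
gives Theorem~\ref{th:main}.

The first part of the corollary follows by substitution. The second follows by
integrating over $0\le\epsilon\le d$, since $\tau\ge1$.
\proofbox

\section{Finishing the Proof for the Other Models}\label{se:other}

In this section we prove Theorem~\ref{th:other}.

The model $\chnd$ is $\cgnd$ conditioned on an event of probability $n^{-r}$. For
$\cind$, group the $d$ matchings into $r$ pairs. Consider a $2$-regular graph on
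$[n]$ whose cycles are all even, $k$ of them being longer than two. It arises from
exactly $2^k$ ordered pairs of perfect matchings, and from exactly $2^k$
permutations. So the union of two random matchings is distributed as the graph of a
uniform permutation conditioned on having only even cycles. That event has
probability $((n-1)(n-3)\cdots1)^2/n!\ge1/n$. Thus, forgetting labels, both models
are $\cgnd$ conditioned on an event of probability at least $n^{-r}$.

Apply Theorem~\ref{th:free} with $K=r+\tau'$ and $\epsilon=C(\log n/n)^{2/3}$, for a
large $C$. In either model, the probability that $\lambda(G)>\rho+\epsilon$ while
$G$ has no small tangle is then $O(n^{-\tau'})$.

Neither model has loops. In a pruned graph of order $k$,
equation~(\ref{eq:degrees}) gives $(\deg x-1)(\deg y-1)\le(k+1)^2$ for $x\ne y$. If
there are no loops, a non-backtracking walk can therefore be extended by two steps
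in at most $(k+1)^2$ ways, and so $\lird\le k+1$. Hence every supercritical tangle
that can occur has order at least $\tau'$. In both models a fixed graph of order
$k$ occurs with probability $O(n^{-k})$, so a small tangle occurs with probability
$O(n^{-\tau'})$. This proves Theorem~\ref{th:other}.
\proofbox

\section{Closing Remarks}\label{se:closing}

We end with three questions that the above does not answer.

\paragraph{A matching lower bound:}
We expect the probability in Theorem~\ref{th:main} to be at least
$c\exp(-Cn\epsilon^{3/2})$ for small $\epsilon$. This would show that
$(\log n/n)^{2/3}$ is the exact order of the least $\epsilon$ for which Friedman's
theorem holds. What is known is that this least $\epsilon$ is not $O(n^{-2/3})$, and
by Corollary~\ref{cr:main} that it is $O((\log n/n)^{2/3})$.

\paragraph{When $d-1$ is a square:}
Here a vertex with $\tau+1$ loops has $\lird$ exactly $\sqrt q$. For fixed
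$\epsilon$ the exponent is $\tau+1$, by (\ref{eq:cgtv}), so in that range
(\ref{eq:cgtv}) is stronger than Theorem~\ref{th:main}. Heuristically, a further
cycle of length $\ell$ through such a vertex has probability of order $q^\ell/n$,
and moves an eigenvalue out by an amount of order $q^{-\ell}$. This suggests that
the true polynomial term is $n^{-\tau-1}/\epsilon$. We have not proved this.

\paragraph{Odd $d$:}
Our argument does not cover $\cind$ for odd $d$. It would need analogues of
Lemmas~\ref{lm:rep} and \ref{lm:difference} for functions of a perfect matching.

\end{document}
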